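\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\E}{\mathbf E}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\par\smallskip}
\newcommand{\pf}{\medskip\noindent{\it Proof.} }

\begin{document}
\title{Subharmonic response in cyclic processes:\\ a stable quantum time crystal at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a lattice of quantum spins in dimension $d\ge2$, driven periodically by a Hamiltonian of finite range and coupled to thermal reservoirs of free fermions. For every temperature and every integer $m\ge2$, we construct a drive under which the state converges exponentially fast to a clustering state whose period is $m$ times that of the drive. This behaviour persists under all sufficiently small local perturbations, with no symmetry assumed. Thus an absolutely stable discrete time crystal exists in a quantum system with unitary microscopic dynamics. The proof uses the complex translated Floquet Liouvillean to represent the spin dynamics exactly as Toom's automaton subject to independent faults.
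\end{abstract}

\section{Introduction}

A basic task of nonequilibrium quantum statistical mechanics is to derive the long-time behaviour of a driven system in contact with heat baths. For a small, periodically driven system weakly coupled to reservoirs of free fermions, Abou Salem and Fr\"ohlich [AF] showed that the state settles into a motion with the period of the drive. It has been much discussed whether an infinitely extended system can escape this conclusion and oscillate forever with a multiple of the period. Such a system is called a discrete time crystal; see [Z] for a review. It is {\it absolutely stable} if the oscillation survives every small local perturbation of the drive [KKS]. In this paper we prove that absolutely stable quantum time crystals exist at positive temperature. Our system is a lattice of spins, each site of which is coupled to a reservoir of the kind considered in [AF]. Spins and reservoirs evolve unitarily, and we take no Markovian or scaling limit.

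The first proposals [KLMS, EBN1, KKS] assume many-body localization, and coupling to an environment is expected to destroy them [LM]. Prethermal time crystals [EBN2] are controlled for long but finite times. For classical stochastic automata, stable oscillations follow from Toom's theorem [To], as observed in [BG], and exponential convergence to Toom's phases is proved in [dMP]. The closest work to ours is that of Machado, Zhuang, Yao and Zaletel [MZYZ]. They simulate an oscillating Toom automaton by driven classical oscillators in a Langevin bath, and they support the required bound on errors numerically. Quantum versions with measurement and feedback are studied in [MRP], and the stability of such automata under perturbations of a quantum channel is discussed in [RGK]. The Lindblad time crystals of [OT] are shown to be robust under changes of parameters and under perturbations preserving a dynamical symmetry. Threshold theorems for non-Markovian noise [TB, AKP] assume a supply of fresh qubits and do not address convergence to a limiting state. We know of no earlier proof of absolute stability, for all times, for a quantum system with Hamiltonian reservoirs.

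We take from [MZYZ] the idea of running Toom's rule with a drive and a bath. We take from [AF] the method for controlling the bath: one passes to the Floquet Liouvillean and translates it into the complex plane, following [Ho, JP1, JP2]. For one site, this turns the memory of the reservoir into an error that is small in norm. For the lattice, it gives a polymer expansion similar to that of [DK]. Toom's argument does not apply to this expansion directly, because the weights have no sign. The new step is to absorb all weights into the thermal noise. This yields an exact probabilistic representation of the quantum dynamics.

In section 2 we prove the absorption statement in an abstract form and summarize our results. Section 3 describes the model, and section 4 analyzes its Floquet Liouvillean. The main theorem is stated and proved in section 5. In section 6 we deduce that there are real resonances at fractions of the driving frequency. Appendix A contains the combinatorial estimate that we need.

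\section{General considerations}

Let $\alpha^t$ be the Heisenberg evolution generated by a Hamiltonian of period $T$. We call a state $\omega$ {\it $m$-subharmonic} if $m$ is the least positive integer with $\omega\circ\alpha^{mT}=\omega$. We look for subharmonic states that are attractive, have decaying correlations, and persist under perturbations.

Two points of $\Z^d$, or of space-time $\Z^{d+1}$, are {\it adjacent} if their distance in the maximum norm is one. Connectedness always refers to this relation. At most $C_d^N$ connected sets of $N$ points contain a given point, where $C_d=3^{d+1}e$. For a space-time set $S$, we write $S_k$ for its slice at time $k$.

Attach an input copy and an output copy of $\C^D$ to each point of a finite space-time set $S$. A {\it process} on $S$ is a sequence of quantum channels with a finite-dimensional memory. The $k$th channel maps the inputs in $S_k$ and the memory to the outputs in $S_k$ and the memory. The memory is trivial at the start and is discarded at the end. The {\it Choi operator} $Z$ of the process is defined by requiring that
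\[
\Tr\Big(Z\bigotimes_k(\rho_k^{\sf T}\otimes A_k)\Big)
\]
be the expectation of $\bigotimes_kA_k$ on the outputs when the input states are $\rho_k$. We use the following realization theorem [CDP, GW]. {\it Suppose that $Z^{(k)}\ge0$ acts on the inputs and outputs up to time $k$, that $Z^{(0)}=1$, and that}
\begin{equation}\label{causal}
\Tr_{{\rm out}(k)}Z^{(k)}=1_{{\rm in}(k)}\otimes Z^{(k-1)},\qquad k=1,\dots,n .
\end{equation}
{\it Then $Z^{(n)}$ is the Choi operator of a process.}

The next proposition says that weak correlations of arbitrary sign can be hidden in independent noise. We write $J^S$ for the tensor product of copies of $J$ over $S$.

\head{Proposition 2.1}
{\it Let $J=(1-p)J_0+pJ_1$, where $0<p<1$, the operators $J_0,J_1$ are Choi operators of channels on $\C^D$, and $J_1\ge q>0$. Let $V$ be a finite space-time set. For $S\subset V$, let $w_S$ be a Hermitian operator on the inputs and outputs in $S$, with $w_\emptyset=1$. Suppose that
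\begin{itemize}
\item[(a)] $\|w_S\|\le\xi^{|S|}$, where $\xi:=pq/(3C_d2^{3^{d+1}})$;
\item[(b)] $w_S$ is the tensor product of the $w_C$ over the components $C$ of $S$;
\item[(c)] for $S\ne\emptyset$, the partial trace of $w_S$ over the outputs in the last slice of $S$ vanishes.
\end{itemize}
Let $F$ contain each point of $V$ independently with probability $p$. Then
\begin{equation}\label{mix}
\sum_{S\subset V}w_S\otimes J^{V\setminus S}=\E\Big[\bigotimes_CZ_C\otimes J_0^{V\setminus F}\Big],
\end{equation}
where $C$ runs over the components of $F$. Each $Z_C$ is the Choi operator of a process on $C$, and is determined by the $w_S$ with $S\subset C$.}

\pf Expand $J$ at every point outside $S$, and let $F$ be the union of $S$ and the points where $J_1$ was chosen. The left side of (\ref{mix}) becomes $\E[Z_F\otimes J_0^{V\setminus F}]$, with
\[
Z_F:=\sum_{S\subset F}p^{-|S|}w_S\otimes J_1^{F\setminus S}.
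\]
By (b), $Z_F=\bigotimes_CZ_C$. Let $k$ be the last time in $F$. By (c), the trace over the outputs in $F_k$ removes all terms with $S_k\neq\emptyset$. The remaining terms give $1\otimes Z_{F\setminus F_k}$. This is (\ref{causal}), so it remains to prove that $Z_F\ge0$.

Multiply $Z_F$ on both sides by $(J_1^{-1/2})^F$. The result is $\hat Z_F=\sum_{S\subset F}\hat w_S$, where the $\hat w_S$ are Hermitian, satisfy (b), and have norm at most $(\xi/pq)^{|S|}$. We show by induction on $|F|$ that
\begin{equation}\label{ind}
\hat Z_F\ge\tfrac12\hat Z_{F\setminus v}\ge0\qquad\text{for all }v\in F .
\end{equation}
Sorting the sets $S$ by the component $C$ that contains $v$, we get
\[
\hat Z_F=\hat Z_{F\setminus v}+\sum_{C}\hat w_C\,\hat Z_{F\setminus\bar C}.
\]
Here $C\subset F$ is connected and contains $v$, and $\bar C$ consists of $C$ and its neighbours. The two factors in each term act on different spaces, and the second is nonnegative. Their product is therefore at least $-\|\hat w_C\|\hat Z_{F\setminus\bar C}$. The set $F\setminus\bar C$ arises from $F\setminus v$ by deleting at most $3^{d+1}|C|$ points. So the induction hypothesis gives $\hat Z_{F\setminus\bar C}\le2^{3^{d+1}|C|}\hat Z_{F\setminus v}$. Hence
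\[
\hat Z_F\ge\Big(1-\sum_{N\ge1}3^{-N}\Big)\hat Z_{F\setminus v},
\]
which is (\ref{ind}). $\Box$

\medskip
The induction is an operator version of Dobrushin's argument for polymer partition functions [Do]. A related absorption of signed terms into a state of full rank is used in [BLMT].

\head{Summary of main results}
For given $m\ge2$ and given reservoirs, we specify a translation invariant drive of finite range. Corollary 4.3 shows that, for every small perturbation of this drive, the exact spin dynamics is an average of quantum circuits with independent faults. Theorem 5.3 is our main result. It provides $m$ subharmonic states that the drive permutes cyclically. They have exponentially decaying spin correlations, and each attracts a set of product states with nonempty interior at an exponential rate. The oscillation persists for all times even if the perturbation is not periodic. Corollary 6.1 identifies the real resonances as the multiples of $2\pi/mT$.

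\section{The Model}

Fix $d\ge2$, $m\ge2$ and an inverse temperature $0<\beta<\infty$.

\subsection{The spins}

Each site $x\in\Z^d$ carries two $m$-level systems, a {\it register} and an {\it ancilla}. Their joint basis vectors are $|s,a\rangle$, with $s,a\in\Z_m$. We set $D=m^2$ and write $\cA_X$ for the matrix algebra of the spins in a finite set $X$.

Let ${\rm maj}(s,s',s'')$ be the value that occurs at least twice, or $s$ if all three differ. Let $G_x$ be the permutation of basis vectors that performs
\[
a_x\mapsto a_x+1+{\rm maj}(s_x,s_{x+e_1},s_{x+e_2})
\]
and changes no other label. These unitaries commute with each other. We also use the on-site unitaries
\[
W_1|s,a\rangle=|a,s\rangle,\qquad W_2|s,a\rangle=|s+a,s\rangle .
\]
For a unitary $W$, let ${\sf h}(W)=i\log W$ be a self-adjoint function of $W$, so that $e^{-i{\sf h}(W)}=W$.

On the ancilla, with $a=0,\dots,m-1$ and $\Delta>0$, define
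\[
h=\Delta\sum_aa|a\rangle\langle a|,\qquad \sigma=\sum_{a\ge1}|a-1\rangle\langle a|,\qquad Q=\sigma+\sigma^* .
\]
Let $\tau=\sum_a\tau_a|a\rangle\langle a|$ be the Gibbs state of $h$ at inverse temperature $\beta$.

\subsection{The reservoirs}

Each site has its own reservoir, described by the CAR algebra over $L^2(\R^+,du)$. This algebra is generated by the fields $\varphi(f)=b^*(f)+b(f)$, and its free dynamics is $f\mapsto e^{itu}f$. The equilibrium state $\omega_\beta$ is the gauge invariant quasi-free state with density $(1+e^{\beta u})^{-1}$. Set
\[
g_f(u)=(1+e^{-\beta u})^{-1/2}\begin{cases}f(u),&u>0,\\ \overline{f(-u)},&u<0,\end{cases}
\qquad g_f^\#(u)=e^{-\beta u}g_f(u).
\]
Fix $0<\kappa<\pi/2\beta$. We call $f$ {\it admissible} if $g_f$ and $g_f^\#$ belong to the Hardy class of the strip $|{\rm Im}\,u|<2\kappa$, with norm $\|g\|_{H^2}=\sup_{|\vartheta|<2\kappa}\|g(\cdot+i\vartheta)\|_2$. We then put
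\[
|f|=2\|g_f\|_{H^2}+2\|g_f^\#\|_{H^2}.
\]
The functions $\mathsf p(iu)e^{-u^2}$, with $\mathsf p$ a real polynomial, are admissible and dense in $L^2(\R^+)$.

We use the Araki-Wyss representation [AW] in the form used in [JP2, AF]. Let $\cF$ be the fermionic Fock space over $L^2(\R)$, with vacuum $\Omega$, number operator $N$, and annihilation operators $c(g)$. The state $\omega_\beta$ is represented by $\Omega$, the free dynamics is generated by $L^R=d\Gamma(u)$, and $\varphi(f)$ acts as
\[
\varphi^l(f)=c^*(g_f)+c(g_f).
\]
For admissible $f$, define also
\[
\varphi^r(f)=\big(c^*(g_f)-c(g^\#_f)\big)(-1)^N .
\]
The substitution $u\mapsto-u$ gives $\langle g_{f'},g_f\rangle=\langle g_f^\#,g_{f'}\rangle$. Hence $\varphi^r(f)$ commutes with every $\varphi^l(f')$. It agrees with $\varphi^l(f)$ on $\Omega$, so it implements right multiplication: $\varphi^r(f)B\Omega=B\varphi(f)\Omega$.

\subsection{The coupled system}

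Let $\cO_X$ be the tensor product of the spin and reservoir algebras in $X$, and let $\cO$ be the norm closure of their union. As in [AF], different reservoirs commute.

The reference drive has period $T=3+2t_c$ and is given by $H^0(t)=\sum_xH^0_x(t)$, where
\[
H^0_x(t)=\begin{cases}
{\sf h}(G_x),&0\le t<1,\\
{\sf h}(W_{1,x}),&1\le t<2,\\
h_x+\lambda Q_x\varphi_x(f),&2\le t<2+t_c,\\
{\sf h}(W_{2,x}),&2+t_c\le t<3+t_c,\\
h_x+\lambda Q_x\varphi_x(f),&3+t_c\le t<T.
\end{cases}
\]
During the two intervals of length $t_c$, the reservoirs cool the ancillas. The full dynamics is generated by the free reservoir dynamics together with
\[
H^0(t)+\sum_X\Phi_X(t),
\]
where $X$ runs over the finite connected sets.

To describe the perturbation $\Phi$, let $\cC_X\subset\cO_X$ consist of the sums
\[
B=\sum_iA_i\otimes\varphi_{x_{i1}}(f_{i1})\cdots\varphi_{x_{ik_i}}(f_{ik_i}),\qquad
\sum_i\|A_i\|\prod_l|f_{il}|<\infty .
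\]
Here $A_i\in\cA_X$, $x_{il}\in X$, $k_i\ge0$, and the $f_{il}$ are admissible. Let $\|B\|_*$ be the infimum of the last sum over all such representations. The union of the $\cC_X$ is dense in $\cO$. Our assumptions are as follows.

\begin{itemize}
\item[(A1)] {\it Regularity of the form factor.} The function $f$ in $H^0$ is admissible and nonzero.
\item[(A2)] {\it Smallness of the perturbation.} Each $\Phi_X(t)\in\cC_X$ is self-adjoint and continuous in $t$, except for finitely many jumps per period at times independent of $X$. There is a locally bounded function $\gamma$ such that
\[
\|\Phi_X(t)\|_*\le\gamma(t)\,\epsilon^{|X|},\qquad\int_{kT}^{(k+1)T}\gamma(t)\,dt\le1\quad\text{for all }k .
\]
\item[(A3)] {\it Periodicity.} $\Phi_X(t+T)=\Phi_X(t)$.
\end{itemize}

The constants $\Delta,\lambda,t_c,\epsilon$ will be chosen in section 5. Every sufficiently weak, piecewise continuous spin interaction of finite range satisfies (A2). No symmetry or translation invariance is required. The perturbation may also change the coupling to the reservoirs or add local interactions among the fermions. Since only a time integral has to be small, the total drive may be smooth in $t$.

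Let $\alpha^t_\Lambda$ be the dynamics obtained by keeping the terms supported in a cube $\Lambda$. For small $\epsilon$, the Lieb-Robinson bound implies that $\alpha^t(B)=\lim_\Lambda\alpha_\Lambda^t(B)$ exists in norm for every local $B$ and extends to $\cO$ [NSY].

Given $0<p<1$ and $j\in\Z_m$, let $\cI_j$ be the set of initial states
\begin{equation}\label{init}
\omega_\rho=\bigotimes_x(\rho_x\otimes\omega_\beta),\qquad\rho_x=(1-p)|j,0\rangle\langle j,0|+p\rho_x',
\end{equation}
where the $\rho'_x$ are arbitrary density matrices.

\section{The Floquet Liouvillean}

In this section we work in a cube $\Lambda$. Equip $\cA_x$ with the Hilbert-Schmidt norm, and put $\cH_X=\bigotimes_{x\in X}(\cA_x\otimes\cF)$. For $B=A\otimes B'\in\cO_X$, write $B\Omega=A\otimes B'\Omega\in\cH_X$. Each $B\in\cC_X$ defines left and right multiplication operators $B^l$ and $B^r$ on $\cH_X$. If $H'(t)$ denotes the drive including $\Phi$, the C-Liouvillean is
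\[
L(t)=\sum_xL^R_x+H'(t)^l-H'(t)^r .
\]
Its propagator is defined by $\partial_s\cU(s,t)=-iL(s)\cU(s,t)$ and $\cU(t,t)=1$. It satisfies
\[
\cU(0,t)B\Omega=\alpha_\Lambda^t(B)\Omega,\qquad \cU(s,t)(1\otimes\Omega)=1\otimes\Omega .
\]
Under (A3), the Floquet Liouvillean is ${\sf K}=-i\partial_t+L(t)$, with periodic boundary conditions. We work with its monodromy, which is the action of $e^{iT{\sf K}}$ on the fibre over $t=0$. More generally, without (A3), we set $M_k=\cU((k-1)T,kT)$.

Conjugate by the second quantization of the translation $g\mapsto g(\cdot+\theta)$, in all reservoirs. This replaces
\[
L^R\ \text{by}\ L^R+\theta N,\qquad c^*(g)\ \text{by}\ c^*(g(\cdot+\theta)),\qquad c(g)\ \text{by}\ c(g(\cdot+\bar\theta)).
\]
The deformed operators $B^l,B^r$ are analytic for $|{\rm Im}\,\theta|<2\kappa$ and have norm at most $\|B\|_*$. By the Dyson series, $\cU(s,t)$ with $s\le t$ is analytic for $0<{\rm Im}\,\theta<2\kappa$ and strongly continuous up to the real axis.

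Real translations fix $\Omega$. They commute with spin operators and with the vacuum projection $P$ of each reservoir. Therefore vacuum expectations of products of propagators, spin operators and vacuum projections do not depend on $\theta$. {\it From now on we take $\theta=i\kappa$}, unless stated otherwise.

We begin with a single site. Let $M_x$ be its monodromy when $\Phi$ and the term ${\sf h}(G_x)$ are omitted. Let $\cN$ be the channel
\begin{equation}\label{N}
\cN(\rho)=\sum_{s,a,a',a''}\langle s,a|\rho|s,a\rangle\,\tau_{a'}\tau_{a''}\,|a+a',a''\rangle\langle a+a',a''| ,
\end{equation}
and put $M^0=\cN^*\otimes P$.

\head{Lemma 4.1}
{\it Assume (A1) and $g_f(\Delta)\ne0$. For every $\delta>0$ there are $\lambda>0$ and $t_c<\infty$ such that $\|M_x-M^0\|\le\delta$.}

\pf During cooling, the register does not evolve. The generator for the ancilla and its reservoir is $L=L_0+\lambda I$, where $L_0=[h,\cdot]+L^R+i\kappa N$ and $I$ is bounded. We analyze it as in [JP1, JP2, AF].

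The operator $L_0$ is normal. Its spectrum consists of the eigenvalues $e$ of $[h,\cdot]$, with total projection $P$, and a part contained in ${\rm Im}\,z\ge\kappa$. For small $\lambda$, the Riesz projection $P_\lambda$ of $L$ for these eigenvalues satisfies $\|P_\lambda-P\|=O(\lambda)$. For $\psi$ in the domain of $L$ with $P_\lambda\psi=0$, it follows that
\[
{\rm Im}\langle\psi,L\psi\rangle\ge\kappa\|(1-P)\psi\|^2-O(\lambda)\|\psi\|^2\ge\tfrac\kappa2\|\psi\|^2 .
\]
Hence $e^{itL}(1-P_\lambda)\to0$ in norm as $t\to\infty$.

Since $PIP=0$, the eigenvalues of $iL$ on the range of $P_\lambda$ are $ie+\lambda^2\mu+o(\lambda^2)$. Here $\mu$ is an eigenvalue of the block $e$ of
\[
\cD=-\bigoplus_e\int_0^\infty P_eIe^{it(L_0-e)}IP_e\,dt ,
\]
and $P_e$ is the eigenprojection of $L_0$; see [Ka], chapter II. The integrand is independent of $\theta$, and at $\theta=0$ this is Davies' formula [Da]. Thus
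\[
\cD B=i[h',B]+\gamma_+\big(\sigma^*B\sigma-\tfrac12\{\sigma^*\sigma,B\}\big)+\gamma_-\big(\sigma B\sigma^*-\tfrac12\{\sigma\sigma^*,B\}\big),
\]
where $h'$ is real and diagonal and $\gamma_\pm=2\pi|g_f(\pm\Delta)|^2>0$.

We have $\gamma_-=e^{-\beta\Delta}\gamma_+$, so $\Tr(\tau\cD B)=0$ for all $B$. Suppose $\cD B=\mu B$. Taking the $\tau$-expectation of $\cD(B^*B)-\cD(B^*)B-B^*\cD(B)$ gives
\[
-2\,{\rm Re}\,\mu\;\Tr(\tau B^*B)=\gamma_+\Tr\big(\tau[\sigma,B]^*[\sigma,B]\big)+\gamma_-\Tr\big(\tau[\sigma^*,B]^*[\sigma^*,B]\big).
\]
So ${\rm Re}\,\mu<0$ unless $B$ is a scalar. The eigenvalue $0$ is algebraically simple, since $\cD B=1$ is impossible. Its projection is $\Pi B=\Tr(\tau B)1$.

Consequently, for small $\lambda>0$, all eigenvalues of $L$ on the range of $P_\lambda$ have positive imaginary part, except for one simple eigenvalue. The latter is zero, because $L(1\otimes\Omega)=0$. Its projection tends to $\Pi\otimes P$ as $\lambda\to0$. Thus, in norm,
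\[
\lim_{\lambda\to0}\lim_{t\to\infty}e^{itL}=\Pi\otimes P .
\]
In this limit each cooling interval replaces the ancilla state by $\tau$. Outside the cooling intervals, the reservoir evolves by a contraction that fixes $P$. Applying $W_1$, a replacement, $W_2$ and a second replacement gives the channel (\ref{N}). $\Box$

\medskip
Let $\cG(B)=G^*BG$, where $G$ is the product of the gates $G_x$ supported in $\Lambda$. We use the same symbol for its action on $\cH_\Lambda$.

\head{Theorem 4.2}
{\it Let $\delta,\lambda,t_c$ be as in Lemma 4.1. There is $\epsilon>0$, independent of $\Lambda$, such that (A2) implies
\begin{equation}\label{exp}
M_k=\cG\sum_{Y\subset\Lambda}R_{Y,k}\otimes(M^0)^{\Lambda\setminus Y},\qquad R_{\emptyset,k}=1,
\end{equation}
where the operators $R_{Y,k}$ on $\cH_Y$ have the following properties.
\begin{itemize}
\item[(i)] $\|R_{Y,k}\|\le(2\delta)^{|Y|}$.
\item[(ii)] $R_{Y,k}$ factorizes over the components of $Y$.
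\item[(iii)] $R_{Y,k}(1\otimes\Omega)=0$ for $Y\ne\emptyset$.
\item[(iv)] $R_{Y,k}$ is the complex translate of an operator $B\Omega\mapsto{\mathcal R}(B)\Omega$, where ${\mathcal R}$ is a linear map on $\cO_Y$ that preserves adjoints.
\end{itemize}
They do not depend on $\Lambda$ if $Y$ has distance greater than $2$ from its complement. Under (A3), they do not depend on $k$.}

\pf We take $k=1$ and drop this index. First we remove the gates $G_x$. Let $H_G=\sum_x{\sf h}(G_x)$, and let $\bar X$ be the set of sites of $\Lambda$ within distance one of $X$. Define
\[
\tilde\Phi_Y(t)=\sum_{X:\,\bar X=Y}e^{-i(1-t)H_G}\Phi_X(t)e^{i(1-t)H_G}\qquad(0\le t<1),
\]
and $\tilde\Phi_Y(t)=\Phi_Y(t)$ for $t\ge1$. The gates commute, so $\tilde\Phi_Y(t)\in\cC_Y$. Since $|\bar X|\le3^d|X|$,
\[
\epsilon_Y:=2\int_0^T\|\tilde\Phi_Y(t)\|_*\,dt\le2\big(2\epsilon^{3^{-d}}\big)^{|Y|}.
\]
For $Y\subset\Lambda$, let $\tilde M^Y$ be the monodromy on $\cH_Y$ generated by the on-site terms that define $M_x$, $x\in Y$, together with the $\tilde\Phi_X$, $X\subset Y$. Passing to the interaction picture on $[0,1]$ gives $M=\cG\tilde M^\Lambda$.

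Expand $\tilde M^Y$ in its Dyson series in $\tilde\Phi$. Collect the terms whose supports have union $Y'$. This gives
\[
\tilde M^Y=\sum_{Y'\subset Y}E_{Y'}\otimes\bigotimes_{x\in Y\setminus Y'}M_x ,
\]
with $E_{Y'}$ independent of $Y$. The on-site propagator over a time $t$ has norm at most $e^{bt}$, where $b=2\lambda\|Q\||f|$. Hence
\[
\|E_Y\|\le e^{bT|Y|}\sum_{\mathcal X}\prod_{X\in\mathcal X}(e^{\epsilon_X}-1),
\]
where $\mathcal X$ runs over the families of distinct connected sets with union $Y$.

Choose $\delta'\le1/2C_d$ with $e^{bT+1}\delta'\le\delta$. Then choose $\epsilon$ so small that $e^{\epsilon_X}-1\le\delta'^{\,2|X|}$ for all $X$. Since $\sum_{X\in\mathcal X}|X|\ge|Y|$, we obtain
\[
\|E_Y\|\le(e^{bT}\delta')^{|Y|}\prod_{X\subset Y\ {\rm connected}}(1+\delta'^{\,|X|})\le(e^{bT+1}\delta')^{|Y|}\le\delta^{|Y|}.
\]
Now put
\[
R_Y=\sum_{Y'\subset Y}E_{Y'}\otimes\bigotimes_{x\in Y\setminus Y'}(M_x-M^0).
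\]
This satisfies (i). Also $\tilde M^Y=\sum_{Y'\subset Y}R_{Y'}\otimes(M^0)^{Y\setminus Y'}$, which proves (\ref{exp}). M\"obius inversion gives
\[
R_Y=\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}\,\tilde M^{Y'}\otimes(M^0)^{Y\setminus Y'}.
\]
Each $\tilde M^{Y'}$ factorizes over the components of $Y'$. The operators $\tilde M^{Y'}$ and $M^0$ fix $1\otimes\Omega$, and at $\theta=0$ they implement completely positive maps. This proves (ii), (iii) and (iv). The last two assertions follow from the construction. $\Box$

\medskip
We now fix the parameters in terms of a number $0<p<1$. By (A1), the zeros of $g_f$ are isolated. So we may choose $\Delta$ with
\[
g_f(\Delta)\neq0,\qquad\tau_0^2\ge1-p/2 .
\]
Let $\cN_0$ be the channel that measures $(s,a)$ and prepares $|a,0\rangle$. The Choi operators $J$ of $\cN$ and $J_0$ of $\cN_0$ are diagonal, and their entries are the transition probabilities. Hence
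\[
J=(1-p)J_0+pJ_1,\qquad J_1\ge q:=\tau_{m-1}^2,
\]
where $J_1$ is the Choi operator of a channel. With $\xi$ as in Proposition 2.1, set $\delta=\xi/2D^2$. Choose $\lambda,t_c$ by Lemma 4.1, and then $\epsilon$ by Theorem 4.2.

For a set $F\subset\Lambda\times\{0,\dots,n\}$ of {\it faults}, define the following circuit. Site $x$ starts in $\rho'_x$ if $(x,0)\in F$, and in $|j,0\rangle$ otherwise. Step $k=1,\dots,n$ first applies $G$. It then applies $\cN_0$ at each $x$ with $(x,k)\notin F$. On each component $C$ of $F\cap\{k\ge1\}$, it applies the step at time $k$ of a process $Z_C$ with its own memory. Let $\rho_F$ be the final spin state.

\head{Corollary 4.3}
{\it Assume (A1) and (A2), with the parameters just chosen. There are processes $Z_C$, determined by the $R_{Y,k}$ with $Y\subset C_k$, such that
\begin{equation}\label{rep}
\omega_\rho(\alpha_\Lambda^{nT}(A))=\E\,\rho_F(A),\qquad A\in\cA_\Lambda,\quad\omega_\rho\in\cI_j .
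\end{equation}
Here each point belongs to $F$ independently with probability $p$.}

\pf For an operator $R$ on $\cH_Y$ and $\varrho,A\in\cA_Y$, let $R[\varrho,A]$ be the operator
\[
\psi\mapsto\big(\Tr(\varrho\,\cdot)\otimes1\big)R(A\otimes\psi)
\]
on the reservoirs in $Y$. For $S\subset V=\Lambda\times\{1,\dots,n\}$, define $w_S$ by
\begin{equation}\label{w}
\Tr\Big(w_S\bigotimes_k(\varrho_k^{\sf T}\otimes A_k)\Big)
=\Big\langle\Omega,\prod_{k=1}^n\big(R_{S_k,k}[\varrho_k,A_k]\otimes P^{\Lambda\setminus S_k}\big)\Omega\Big\rangle ,
\end{equation}
with $k$ increasing from left to right. We check the hypotheses of Proposition 2.1.

Taking matrix units for $\varrho_k$ and $A_k$ and using (i), we see that the entries of $w_S$ are at most $(2\delta)^{|S|}$ in modulus. The matrix has size $D^{2|S|}$, so (a) holds. If two components of $S$ visit the same site, a rank-one projection $P$ acts on that reservoir between the visits. Together with (ii), this gives (b). Property (iii) gives (c). Finally, (\ref{w}) is independent of $\theta$. At $\theta=0$, property (iv) shows that replacing all $\varrho_k,A_k$ by their adjoints conjugates its value. So $w_S$ is Hermitian.

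The left side of (\ref{rep}) equals
\[
\big(\Tr(\rho\,\cdot)\otimes\langle\Omega|\big)M_1\cdots M_n(A\otimes\Omega),\qquad\rho=\bigotimes_{x\in\Lambda}\rho_x .
\]
Insert (\ref{exp}), and insert a complete set of spin matrix units on both sides of each $\cG$. The result is a linear function of $\sum_Sw_S\otimes J^{V\setminus S}$, with coefficients depending only on $\rho$, $G$ and $A$. Applied to the Choi operator of a process on $V$, the same function gives the expectation of $A$ in the circuit that alternates $G$ with the steps of that process. Now use (\ref{mix}), and expand the initial state by (\ref{init}). $\Box$

\medskip
This proof used only (\ref{exp}) and the properties (i)--(iv).

\section{Convergence to subharmonic states}

The {\it predecessors} of $(x,k)$ are the points $(x,k-1)$, $(x+e_1,k-1)$ and $(x+e_2,k-1)$. Let $F$ be a set of faults that is bounded below in time, and consider only times up to $n$. Put
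\[
F^+=F\cup\{(x,k+1):(x,k)\in F\}.
\]
The set $\cB(F)$ of {\it bad} points is the smallest set that contains $F^+$ and contains every point with at least two bad predecessors. All other points are {\it good}. In a cube $\Lambda$, we also declare $(x,k)$ bad if $k\ge1$ and the gate $G_x$ is absent.

\head{Lemma 5.1}
{\it The final state of the circuit is
\begin{equation}\label{prod}
\rho_F=\bigotimes_K\rho_K\otimes\bigotimes_{x:\,(x,n)\ {\rm good}}|j+n,0\rangle\langle j+n,0| ,
\end{equation}
where $K$ runs over the components of $\cB(F)$ that reach time $n$. For $K$ away from the boundary, the state $\rho_K$ on $K_n$ is determined by $j$, $K$, $F\cap K$, the processes $Z_C$ with $C\subset K$, and the $\rho_x'$ with $(x,0)\in K$.}

\pf We prove this form at every time $k$, including in $\rho_K$ the memories of the processes inside $K$. It holds at $k=0$. Assume it at time $k$, and apply the commuting gates $G_x$.

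A good register is in a basis state and is only read by the gates, so it acts as a fixed classical parameter. The three sites read by $G_x$ are mutually adjacent. Hence $G_x$ meets at most one bad component. If it meets one, assign the ancilla at $x$ to that component. Otherwise this ancilla stays in a fixed basis state. The state after the gates is thus still a product over components.

If $(x,k+1)$ is bad, it is adjacent to all three of its predecessors. So the register and the ancilla at $x$ are each either in a fixed basis state or assigned to the component of $(x,k+1)$. Each process $Z_C$ also lies within one component. The operations at bad points therefore preserve the product form.

If $(x,k+1)$ is good, then $(x,k)\notin F$, and the ancilla at $x$ was in the state $|0\rangle$ before the gates. At least two of the registers read by $G_x$ have the value $j+k$. Hence the ancilla is now in the state $|j+k+1\rangle$. Since $(x,k+1)\notin F$, the channel $\cN_0$ is applied. It amounts to discarding the register and preparing $|j+k+1,0\rangle$.

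All operations on a component involve only the data listed in the lemma. $\Box$

\medskip
The next estimate is of Toom's type. We prove it in App. A.

\head{Lemma 5.2}
{\it For every $\eta>0$ there is $p>0$ with the following property. Let $F$ contain each point of $\Z^d\times\{k_0,\dots,n\}$ independently with probability $p$. For every point $v$ and integer $r\ge0$, the probability that $v$ is bad and its component contains a point at distance at least $r$ from $v$ is at most $\eta e^{-r}$.}

\medskip
Fix $0<\eta<1/2$, take $p$ from this lemma, and choose the other parameters as in section 4. In infinite volume, all components of $\cB(F)$ are almost surely finite, and (\ref{prod}) defines $\rho_F$. For fixed $n$, the bad sets in $\Lambda$ and in $\Z^d$ agree at distance greater than $n+1$ from the complement of $\Lambda$. By Lemma 5.1 and dominated convergence, (\ref{rep}) holds with $\alpha$ in place of $\alpha_\Lambda$.

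Let $\Pi_x^j$ be the projection onto the value $j$ of the register at $x$.

\head{Theorem 5.3 (Stable subharmonic response)}
{\it Let $d\ge2$, $m\ge2$, $0<\beta<\infty$ and $0<\eta<1/2$, and assume (A1). There are positive constants $p,\Delta,\lambda,t_c,\epsilon$ such that, for every perturbation satisfying (A2),
\begin{equation}\label{order}
\omega_\rho\big(\alpha^{nT}(\Pi_x^{j+n})\big)\ge1-\eta
\end{equation}
for all $j\in\Z_m$, $\omega_\rho\in\cI_j$, $x\in\Z^d$ and $n\ge0$. If (A3) holds as well, there are states $\omega^{(j)}$ on $\cO$, $j\in\Z_m$, with the following properties.
\begin{itemize}
\item[(i)] For $\omega_\rho\in\cI_j$ and $A\in\cA_X$,
\[
|\omega_\rho(\alpha^{nT}(A))-\omega^{(j+n)}(A)|\le2|X|\,\|A\|\,e^{-n}.
\]
For $B\in\cC_X$, the corresponding difference is at most $C_Be^{-n}$. For every $B\in\cO$ and $t\ge0$,
\[
\lim_{n\to\infty}\omega_\rho(\alpha^{nmT+t}(B))=\omega^{(j)}(\alpha^t(B)).
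\]
\item[(ii)] $\omega^{(j)}\circ\alpha^T=\omega^{(j+1)}$ and $\omega^{(j)}(\Pi_x^j)\ge1-\eta$. In particular, each $\omega^{(j)}$ is $m$-subharmonic.
\item[(iii)] For $A\in\cA_X$ and $A'\in\cA_{X'}$, with $X$ and $X'$ at distance $\ell\ge1$,
\[
|\omega^{(j)}(AA')-\omega^{(j)}(A)\omega^{(j)}(A')|\le6(|X|+|X'|)\|A\|\|A'\|e^{-\ell/2}.
\]
\end{itemize}}

\pf The bound (\ref{order}) follows from (\ref{rep}), (\ref{prod}) and Lemma 5.2 with $r=0$.

For the rest, we use the following observation.
\begin{quote}
$(*)$ Let $F'\subset F$, and let $K$ be a component of $\cB(F)$ with $F\cap K\subset F'$. Then $K$ is a component of $\cB(F')$.
\end{quote}
Indeed, $\cB(F')\subset\cB(F)$. The faults or bad predecessors that make a point of $K$ bad all lie in $K$. So $K\subset\cB(F')$, by induction on time.

\smallskip
\noindent(i) Let $\omega_\rho\in\cI_j$ and $\omega_{\tilde\rho}\in\cI_{\tilde j}$. Let $\tilde n\ge n$, with $j+n=\tilde j+\tilde n$ in $\Z_m$. By (A3), we may shift the second evolution so that it starts at time $n-\tilde n$ and ends at time $n$. The two circuits then use the same processes $Z_C$ at positive times, and their good sites have the same values.

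Couple them by using a fault set $F$ for the second and $F\cap\{k\ge0\}$ for the first. Suppose that no component of $\cB(F)$ meeting $X\times\{n\}$ reaches time $0$. Then $(*)$ and Lemma 5.1 show that the two final states agree on $X$. By Lemma 5.2, the exceptional probability is at most $|X|e^{-n}$. Hence
\begin{equation}\label{cauchy}
|\omega_\rho(\alpha^{nT}(A))-\omega_{\tilde\rho}(\alpha^{\tilde nT}(A))|\le2|X|\,\|A\|\,e^{-n},\qquad A\in\cA_X .
\end{equation}

To include the reservoirs, let $B=B^*\in\cC_Y$, where $Y$ is connected. Pick a Hermitian $E\in\cA_Y$ with $\Tr E=0$ and $\Tr E^2=1$. Append to both evolutions an auxiliary last step of the form (\ref{exp}), in which
\[
R_Y=\nu\,|B\Omega\rangle\langle E\otimes\Omega|
\]
and all other $R_{Y'}$ with $Y'\neq\emptyset$ vanish. Here $B\Omega$ is complex translated. For small $\nu>0$, this step has the properties (i)--(iv) of Theorem 4.2. So the proof of (\ref{cauchy}) applies to the expectation of $E$ after it. This expectation is
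\[
\omega_\rho\circ\alpha^{nT}\big(\cG((\cN^*)^Y(E))+\nu\,\cG(B)\big).
\]
The first term is a local spin observable and obeys (\ref{cauchy}). Hence $\cG(B)$ obeys (\ref{cauchy}) with a constant depending on $B$. In infinite volume, $\cG$ maps $\bigcup_Y\cC_Y$ onto itself, so the same is true for every element of this union.

It follows that $\omega_\rho\circ\alpha^{nmT}$ converges on a dense subspace, and hence on $\cO$. The limit is a state $\omega^{(j)}$ that does not depend on $\omega_\rho\in\cI_j$. Letting $\tilde n\to\infty$ through multiples of $m$ gives the two estimates in (i). The last assertion follows from $\alpha^{nmT+t}=\alpha^{nmT}\circ\alpha^t$.

\smallskip
\noindent(ii) The first identity follows from (i) with $t=T$, and the inequality follows from (\ref{order}). Since $\eta<1/2$ and the $\Pi_x^j$ are mutually orthogonal, the $m$ states are distinct.

\smallskip
\noindent(iii) Let $\|A\|=\|A'\|=1$, and let $r$ be the largest integer less than $\ell/2$. The space-time neighbourhoods $U$ and $U'$ of radius $r$ of $X\times\{n\}$ and $X'\times\{n\}$ are disjoint. Consider the event that all bad components meeting the first set stay in $U$, and all those meeting the second stay in $U'$. Its complement has probability at most $\pi_0=(|X|+|X'|)e^{-\ell/2}$.

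On this event, $(*)$ and Lemma 5.1 give
\[
\rho_F(A)=\rho_{F\cap U}(A),\qquad\rho_F(A')=\rho_{F\cap U'}(A'),\qquad\rho_F(AA')=\rho_F(A)\rho_F(A').
\]
The random variables $\rho_{F\cap U}(A)$ and $\rho_{F\cap U'}(A')$ are independent and bounded by one. Each of the three replacements changes an expectation by at most $2\pi_0$. So the covariance at time $nT$ is at most $6\pi_0$. Now let $n\to\infty$ through multiples of $m$. $\Box$

\section{Subharmonic resonances}

For a small system, the real resonances of the Floquet Liouvillean found in [AF] are the multiples of the driving frequency $2\pi/T$. To compare our result with this, define
\[
\hat B(z)=\sum_{n\ge0}e^{iznT}\omega_\rho(\alpha^{nT}(B)),\qquad{\rm Im}\,z>0 .
\]
In finite volume and for large ${\rm Im}\,z$, this is a matrix element of $(1-e^{izT}M)^{-1}$, where $M$ is the monodromy of ${\sf K}$. We call the poles of its continuation {\it resonances}.

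\head{Corollary 6.1}
{\it Assume (A1)--(A3), with the constants of Theorem 5.3. For $\omega_\rho\in\cI_j$ and $B\in\cC_X$, the function $\hat B$ extends meromorphically to ${\rm Im}\,z>-1/T$. Its poles there are simple and belong to $\frac{2\pi}{mT}\Z$. Every point of this set is a pole for some $B$.}

\pf By Theorem 5.3 (i), $\hat B(z)$ differs from
\[
(1-e^{izmT})^{-1}\sum_{l=0}^{m-1}e^{izlT}\omega^{(j+l)}(B)
\]
by a function analytic in ${\rm Im}\,z>-1/T$. For $z=2\pi r/mT$, take $B=\sum_se^{-2\pi irs/m}\Pi_x^s$. By Theorem 5.3 (ii), each summand in the display is within $2\eta<1$ of $e^{-2\pi irj/m}$. So their sum is not zero. $\Box$

\bigskip
\noindent{\it Remarks.}
\begin{itemize}
\item[(1)] The positions of the real resonances do not move when the perturbation is varied within (A2) and (A3). This is the rigidity of the subharmonic frequency.
\item[(2)] The shift $j\mapsto j+1$ in the definition of $G_x$ may be replaced by any permutation of $\Z_m$, with the same proof. For the identity, one obtains $m$ distinct attractive states of period $T$, whose coexistence is stable under all the perturbations above.
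\item[(3)] The drive is designed for the purpose and depends on the temperature. The value of $\epsilon$ given by the proof is very small. We make no claim about $d=1$, or about a single reservoir shared by all sites.
\end{itemize}

\head{Appendix A}
\noindent{\bf Size of the bad components}
\medskip

We prove Lemma 5.2. The linear functions below, and the way they are distributed over subsets, come from Toom's proof [To] as presented by G\'acs [Ga]. We arrange the argument as an induction that removes one point at a time. For $v=(x,k)$, set
\[
\ell_1(v)=-3x_1-k,\qquad\ell_2(v)=-3x_2-k,\qquad\ell_3(v)=3x_1+3x_2+2k .
\]
Their sum is zero. Between adjacent points they change by at most $4$, $4$ and $8$, respectively.

For each $i$, two of the three predecessors $u$ of $v$ satisfy $\ell_i(u)=\ell_i(v)+1$. A point $v\in\cB(F)\setminus F^+$ has at least two bad predecessors. So we can select a bad predecessor $u_i(v)$ with
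\[
\ell_i(u_i(v))=\ell_i(v)+1 .
\]
Call $K\subset\cB(F)$ {\it closed} if it contains $u_1(v),u_2(v),u_3(v)$ whenever $v\in K\setminus F^+$.

\head{Lemma A.1}
{\it Let $K$ be finite, closed and connected, and let $v_1,v_2,v_3\in K$. There is a connected set $U\subset K$ containing these points such that}
\begin{equation}\label{toom}
|U|+\sum_{i=1}^3\ell_i(v_i)\le17\,(2|U\cap F^+|-1).
\end{equation}

\pf We use induction on $|K|$. If $K$ is a single point, that point belongs to $F^+$, and (\ref{toom}) reads $1\le17$.

Otherwise, let $v$ be a point of $K$ with the latest time. The components of $K\setminus\{v\}$ are closed; call them {\it pieces}. If $v\in F^+$, count $\{v\}$ as one more piece. The lemma holds for every piece. If $v\notin F^+$, replace each $v_i$ that equals $v$ by $u_i(v)$. If any replacement is made, the sum in (\ref{toom}) increases by at least one. The three points now lie in $r$ pieces, where $1\le r\le3$.

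If $r=1$, take the set provided by that piece. Add $v$ to it if a replacement was made. The increase of the sum pays for this extra point.

If $r\ge2$, choose in each of the $r$ pieces a point $y_a$ equal or adjacent to $v$. Form a triple in piece $a$ whose $i$th entry is $v_i$ if $v_i$ lies in that piece, and $y_a$ otherwise. Each triple contains $y_a$. Let $\Sigma_a$ be its sum as in (\ref{toom}), and let $U_a$ be the set provided for it. Since $\sum_i\ell_i(v)=0$,
\[
\sum_a\Sigma_a\ge\sum_i\ell_i(v_i)-16(r-1).
\]
The sets $U_a$ are disjoint, and $U=\{v\}\cup\bigcup_aU_a$ is connected. Therefore
\[
|U|+\sum_i\ell_i(v_i)\le1+16(r-1)+17(2|U\cap F^+|-r)\le17(2|U\cap F^+|-1).
\]
This implies (\ref{toom}) for the original triple as well. $\Box$

\medskip
\noindent{\it Proof of Lemma 5.2.} Suppose that $v$ and $v'$ are joined by a path of bad points and have distance at least $r$. Add to this path all iterated selected predecessors. Since time is bounded below, we obtain a finite, closed and connected set.

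For the triples $(v,v',v')$ and $(v',v,v)$, the sums in (\ref{toom}) are $\pm(\ell_1(v)-\ell_1(v'))$. One of them is nonnegative. Lemma A.1 therefore gives a connected set $U\ni v$ with
\[
N:=|U|\ge r+1,\qquad|U\cap F^+|\ge N/34 .
\]
The union of $U$ and its translate by one step backward in time has at most $2N$ points, and at least $N/68$ of them are faults. For a fixed $U$, this has probability at most $4^Np^{N/68}$. The probability in Lemma 5.2 is thus at most
\[
\sum_{N\ge r+1}\big(4C_d\,p^{1/68}\big)^N .
\]
This is at most $\eta e^{-r}$ if $4C_dp^{1/68}\le\min(1/e,\eta/2)$. $\Box$

\end{document}
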